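\documentclass[12pt, a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\diam}{\operatorname{diam}}
\newenvironment{proof}[1][Proof]{\par\medskip\noindent\emph{#1.}}{\hfill$\Box$\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{A Russo--Seymour--Welsh bound and a reflection principle for the self-avoiding walk on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the uniform $n$-step self-avoiding walk on $\Z^2$, divided by its diameter, follows any prescribed simple curve to any prescribed accuracy with a probability that is bounded away from zero as $n\to\infty$. Consequently, every subsequential scaling limit of its trace has full support among planar continua. In particular, no such limit is deterministic or a.s.\ a line segment. The main tool is a reflection principle with bounded multiplicity, which we prove by linear algebra.
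\end{abstract}

\section{Introduction and main results}

This paper is about the large-scale shape of the self-avoiding walk on the square lattice, the standard model of a long polymer chain in the plane (see \cite{MS}). Informally, one lists all nearest-neighbour paths with $n$ steps which start at the origin and never visit a vertex twice, and picks one of them at random.

Formally, a \emph{path} of length $n$ is a sequence $\omega(0)=0,\omega(1),\ldots,\omega(n)$ of successively adjacent vertices of $\Z^2$, and a \emph{walk} is a self-avoiding path. We identify a path with the polygonal curve through its vertices, and write $\IP_n$ for the uniform measure on walks of length $n$.

The diameter of the walk is predicted to be of order $n^{3/4}$, and the scaling limit to be a variant of SLE$_{8/3}$ \cite{LSW}. It was shown in \cite{DH} that the diameter is $o(n)$. This was made quantitative in \cite{APPP}, and the bound $n\exp(-c\sqrt{\log n})$ was obtained in \cite{Lu}. More is known on the honeycomb lattice, where the observable of \cite{DS} is available: see \cite{KP}, and the preprint \cite{OAI} for the exponent $3/4$.

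These results concern the size of the walk rather than its shape. For critical percolation, the basic fact about shapes is the Russo--Seymour--Welsh (RSW) theorem \cite{Ru,SW}: any macroscopic tube is crossed with a probability bounded below uniformly in the scale. SLE has a corresponding support theorem \cite{TY}. The RSW argument uses positive association, which the self-avoiding walk lacks, while the usual surgeries on walks lose factors that grow with $n$. To our knowledge it was open even whether the walk on $\Z^2$, seen at the scale of its diameter, might converge to a line segment or to some fixed set. We settle this by proving the RSW lower bound for all shapes.

We first need a few definitions. Curves are taken modulo increasing reparametrization, with the metric of \cite{AB},
\[
\D(\Gamma_1,\Gamma_2):=\inf\sup_{t\in[0,1]}|\Gamma_1(t)-\Gamma_2(t)|,
\]
the infimum being over parametrizations. An \emph{arc} is a simple curve. A random map on a set $\mathcal A$ of paths has \emph{load} at most $C$ if $\sum_{\omega\in\mathcal A}\IP(\omega\mapsto\omega')\le C$ for every $\omega'$. It then has at least $|\mathcal A|/C$ possible outputs. Loads multiply under composition. All our maps preserve length.

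\begin{theorem}\label{main}
Let $\Gamma$ be an arc of diameter $1$ starting at the origin, and let $\eta>0$. There exists $C<\infty$ such that for all large $n$,
\[
\IP_n\big(\D(\omega/\diam\omega,\Gamma)\le\eta\big)\ge 1/C .
\]
More precisely, there is a random map of load at most $C$ which sends every walk of diameter at least $C$ to a walk of the same length in this event, and which changes the diameter by a factor of at most $C$.
\end{theorem}

Let $\mathcal K$ be the space of compact connected subsets of the plane which have diameter $1$ and contain the origin. It is compact in the Hausdorff metric, so the laws of the sets $\omega/\diam\omega$ have subsequential weak limits.

\begin{corollary}\label{cor}
Every such limit has support equal to $\mathcal K$.
\end{corollary}

\noindent{\bf Remark} Theorem \ref{main} is a lower bound for the free walk. It does not identify the size of the walk, and it does not give the upper bounds on multiple crossings that tightness in the metric $\D$ would require.

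\medskip
We next describe the two results on which the proof rests. A \emph{frame} is a pair of coordinates $(y,h)$ obtained from $(x_1,x_2)$ or from $(x_1-x_2,x_1+x_2)$ by sign changes and interchange. We call $h$ the height, let $y$ increase to the right, and write $y(i),h(i)$ for the coordinates of a path at time $i$. A step changes each coordinate by at most $1$. Let $R_p\omega$ be the path obtained by reflecting the part of $\omega$ after time $p$ in the horizontal line through $\omega(p)$. The maps $R_p$ are commuting involutions.

Hammersley and Welsh \cite{HW} unfold a walk by reflecting at its highest point. The position of the fold is then forgotten, and many walks may have the same image. We show that the multiplicity becomes bounded if one is allowed to reflect slightly earlier.

Let $\varphi$ be a path of length $n$ whose maximal height $c$ is first attained at time $u$, and suppose that $\varphi[0,u]$ and $\varphi[u,n]$ are self-avoiding. For an integer $w\ge0$, we call $\varphi$ a \emph{$w$-fold}, with \emph{tip} $u$, if one of the following holds.
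\begin{itemize}
\item[(I)] There are $t^-<u<t^+$ such that $\varphi[t^-,t^+]$ is self-avoiding, $h(t^-)=h(t^+)=\min h[t^-,t^+]$, and $h\le c-10w$ on $[0,t^-]$ and on $[t^+,n]$.
\item[(II)] There is $t^-<u$ such that $\varphi[t^-,n]$ is self-avoiding, $h(t^-)=\min h[t^-,n]=\min h[u,n]$, and $h\le c-10w$ on $[0,t^-]$.
\item[(III)] The path $\varphi$ is self-avoiding, $h(0)\le c-10w$, $h(0)<\min h[u,n]$, and $y(n)\ge\max y[0,u]$.
\end{itemize}
Each condition prevents one arm from wrapping around the other and returning to the top.

\begin{theorem}\label{refl}
Fix a frame and $w\ge0$. One can assign to every $w$-fold $\varphi$ a time $p\le u$ such that $h\ge c-2w$ on $[p,u]$ and $R_p\varphi$ is a walk, in such a way that for every $x$, each walk arises from at most $12$ $w$-folds with $c\in[x,x+w]$.
\end{theorem}

The second result says that a nearly straight walk can be bent at bounded cost. For unit vectors $a,b$ with $b\ne-a$, let $V(a,b)$ be the polygonal arc with vertices $0,a,a+b$. Let $g$ be one of the eight linear symmetries of $\Z^2$. We say that $g$ is \emph{available} at $V(a,b)$ if for every $\eta>0$ there are $\delta>0$ and $C<\infty$ with the following property. For every $L\ge1/\delta$ there is a random map $\omega\mapsto\omega'$ of load at most $C$, from the walks with $\D(\omega/L,V(a,b))\le\delta$ to walks, such that for some times $i\le j$:
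\begin{itemize}
\item $\omega'=\omega$ on $[0,i]$, and the steps of $\omega'$ after time $j$ are the images under $g$ of those of $\omega$;
\item both $\omega[i,j]$ and $\omega'[i,j]$ lie within distance $\eta L$ of $La$.
\end{itemize}

\begin{theorem}\label{bend}
If $ga\ne-a$, then $g$ is available at $V(a,a)$.
\end{theorem}

Several ingredients have precedents. Unfolding a zigzag by two reflections, and turning part of a walk at a point where its past and future are separated, are used in \cite{DH}. The closest earlier work is \cite{Lu}, where the planar order of the two arms at a fold, and a second reflection, are used to control multiplicities. The signs in our proof of Theorem \ref{refl} are those of the signed hypercube in \cite{Hu}. Apart from standard facts, the only result we quote is van der Waerden's theorem.

\section{Proof of Theorem \ref{refl}}

For $w=0$ take $p=u$, which is the first time $R_u\varphi$ has height $c$. Now let $w\ge1$. Fix $n$, an integer $x$ and one of the three kinds of fold, and choose the times $t^\pm$ for each fold. In kinds (II) and (III) put $t^+=n$, and in kind (III) put $t^-=0$. Let $t^\circ=t^+$, except in kind (II), where $t^\circ$ is the first time after $u$ at height $h(t^-)$. Let $n_0=n$, except in kind (III), where $n_0\ge u$ is the largest time such that $y\le y(n)$ on $[0,n_0]$.

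Fix a direction of irrational slope pointing down and to the right. Draw a \emph{first ray} from $\varphi(t^-)$ and a \emph{second ray} from $\varphi(t^\circ)$ in this direction. Disregarding their starting points, we have the following in all three kinds.
\begin{itemize}
\item[(R)] The rays are disjoint. The first misses $\varphi[u,t^+]$ and all points of height at least $c-2w$. The second misses $\varphi[t^-,\min(t^+,n_0)]$.
\end{itemize}
Call $\varphi$ right-handed if, far down, the second ray is to the right of the first, and left-handed otherwise. Let $\mathcal U$ be the set of $w$-folds of the given length and kind, with $c\in[x,x+w]$ and a given handedness. It suffices to choose $p$ so that $\varphi\mapsto R_p\varphi$ is injective on $\mathcal U$. Indeed, we can split the integers into blocks of $w+1$ consecutive ones, and any interval of length $w$ meets at most two blocks. We treat the right-handed case, the other being the same with the two sides exchanged.

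Let $\varphi\in\mathcal U$. Call $p\le u$ a \emph{head time} of $\varphi$ if $R_p\varphi$ is a walk, $h(p)\ge x$, $h<h(p)$ before time $p$, and $h\ge x-w$ on $[p,u]$. Call $q\in[1,n_0]$ a \emph{tail time} if $R_q\varphi$ is a walk, the step into time $q$ is not horizontal, and $h\le h(q)$ after time $q$. Tail times are at least $u$, and $u$ is the only time of both types. Planarity enters through the next lemma.

\begin{lemma}\label{square}
Let $p$ be a head time of $\varphi_1\in\mathcal U$ and $q>p$ a tail time of $\varphi_2\in\mathcal U$, with $R_p\varphi_1=R_q\varphi_2$. Then $p$ is a head time of $\varphi_2$, $q$ is a tail time of $\varphi_1$, and $R_p\varphi_2=R_q\varphi_1$.
\end{lemma}

\begin{proof}
Let $\gamma=R_p\varphi_1=R_q\varphi_2$. Heights refer to $\gamma$, and subscripts refer to the two folds. Cut $\gamma$ at $p$ and $q$ into pieces $H,M,T$. Let $H^*$ be the reflection of $H$ in the level $h(p)$, and $T^*$ that of $T$ in the level $h(q)$. Then $HMT^*=\varphi_2$, while $H^*MT$ is a mirror image of $\varphi_1$. Both folds have heights at most $x+w$, and $h(p)\ge x$. Hence $M$ lies in the strip $\{x-w\le h\le x+w\}$.

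We have $R_p\varphi_2=R_q\varphi_1=R_pR_q\gamma$ and $p\le u_2\le q$. All the required conditions on heights follow, and $n_0$ depends only on $y(\cdot)$, which reflections preserve. It remains to show that $H^*MT^*$, a mirror image of $R_pR_q\gamma$, is self-avoiding.

The piece $H^*$ has heights at least $x$, and $T^*$ has heights at most $x+w$. So two of the three pieces can meet only in the strip. The times at which $H^*MT$ is in the strip belong to $[t_1^-,t_1^+]$, and those at which $HMT^*$ is in the strip belong to $[t_2^-,t_2^+]$. Thus neither of these paths has a self-intersection in the strip. We therefore only need to exclude a point $z$ visited by $H^*$ before time $p$ and by $T^*$ after time $q$. Such a point is higher than $h(p)$.

For $k=1,2$, let $\Gamma_k$ consist of the first ray of $\varphi_k$, the piece $\gamma[t_k^-,t_k^\circ]$, and the upward mirror image of the second ray, attached at $\gamma(t_k^\circ)$. Note that $t_k^-<p$ and $t_k^\circ\ge q$. Say that a point off $\Gamma_k$ is \emph{to the right} of $\Gamma_k$ if a generic path from it to the far left crosses $\Gamma_k$ an odd number of times, and \emph{to the left} otherwise. The side is constant on each component of the complement of $\Gamma_k$.

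The curves $\Gamma_1$ and $\Gamma_2$ agree near the horizontal line through $z$. Indeed, their parts before time $p$ lie below $z$. In kind (III) we have $t_1^\circ=t_2^\circ=n$. In kind (II), both times are the first at which $T$ is highest. In kind (I), $\gamma$ has height at least $x+7w$ from time $\min(t_1^+,t_2^+)$ on. So $z$ is on the same side of both curves.

Now follow $H^*$ from $z$ back to time $t_1^-$, and continue along the mirror image of the first ray. This route stays above $h(p)$. By (R) and self-avoidance of $\varphi_1[t_1^-,t_1^+]$, it misses $\Gamma_1$. Since $\varphi_1$ is right-handed, $z$ is to the left of $\Gamma_1$.

Next follow $T^*$ from $z$ to time $t_2^\circ$, and continue along the second ray of $\varphi_2$. For the same reasons this route misses the part of $\Gamma_2$ up to time $q$. It has heights at most $h(q)$, so after a small downward shift it also misses the rest of $\Gamma_2$. Since $\varphi_2$ is right-handed, $z$ is to the right of $\Gamma_2$. This is a contradiction.
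\end{proof}

\begin{proof}[Proof of Theorem \ref{refl}]
For $\epsilon>0$ define matrices with rows indexed by $\mathcal U$ and columns indexed by the walks of length $n$:
\[
P(\varphi,\gamma)=\sum_{\substack{p\text{ head time}\\R_p\varphi=\gamma}}\epsilon^{p},
\qquad
Q(\varphi,\gamma)=\sum_{\substack{q\text{ tail time}\\R_q\varphi=\gamma}}\big(h(q)-h(q-1)\big)\,\epsilon^{-q},
\]
where $h$ refers to $\varphi$. Each coincidence $R_p\varphi_1=R_q\varphi_2$ contributes $\pm\epsilon^{p-q}$ to the entry $(\varphi_1,\varphi_2)$ of $PQ^{\mathsf T}$.

If $p=q$, then $\varphi_1=\varphi_2$ and $p=u$, so these terms form the identity matrix. The terms with $p>q$ are $O(\epsilon)$. By Lemma \ref{square}, each term with $p<q$ is paired with a term of the same size in the transposed entry. The two have opposite signs, because the step into time $q$ is reversed between $\varphi_1$ and $\varphi_2$. Hence
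\[
PQ^{\mathsf T}=I+A(\epsilon)+O(\epsilon)
\]
with $A(\epsilon)$ antisymmetric. For small $\epsilon$ the quadratic form of this matrix is positive definite, so $P$ has rank $|\mathcal U|$. A non-zero term in the expansion of a non-zero maximal minor of $P$ assigns a head time to each $\varphi\in\mathcal U$ in such a way that the walks $R_p\varphi$ are distinct.
\end{proof}

To invert the map of Theorem \ref{refl}, one must know $w$ and the height of the tip to within $O(w+1)$. We now show that for suitably chosen folds this information can be read from the output.

A \emph{descent} of a walk is a pair of times $i\le j$ with $h(i)\ge h(j)$. Its \emph{size} is $h(i)-h(j)$, and its \emph{shadow} is the interval $[h(j),h(i)]$ enlarged at each end by four times the size. Consider a descent of size $\sigma\ge1$, from height $c$ to height $\beta=c-\sigma$, whose shadow is not properly contained in another shadow. Let $u$ be the first time at height $c$ and $v$ the last time at height $\beta$. We call $(u,v)$ a \emph{tooth}. By maximality,
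\begin{equation}\label{tooth}
h<c\text{ on }[0,u),\qquad \beta\le h\le c\text{ on }[u,v],\qquad h>\beta\text{ on }(v,n].
\end{equation}
The reversal $\omega^\dagger(i):=\omega(n)-\omega(n-i)$ takes teeth to teeth. Quantities defined for $\omega^\dagger$ will carry a dagger.

In the next lemma, $\omega$ is called \emph{recoverable} from some data if these data, the number $s$, and approximations of $c$ and $\sigma$ to within $As$ leave at most $C(A)$ possibilities for $\omega$.

\begin{lemma}\label{unfold}
Let $(u,v)$ be a tooth of a walk $\omega$ which visits height $\beta$ before time $u$, and let $1\le s\le\sigma$. In each case below one can choose $p\le u$ with $h\ge c-s/50$ on $[p,u]$, and in (c) also $q\ge v$ with $h\le\beta+s/50$ on $[v,q]$, such that the statement holds.
\begin{itemize}
\item[(a)] The path $R_p\omega$ is self-avoiding on $[0,v]$, and $\omega$ is recoverable from $R_p\omega$ and $v$.
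\item[(b)] If $\omega$ does not visit height $c$ after $v$, then $\omega'=R_p\omega$ is a walk, and $\omega$ is recoverable from $\omega'$.
\item[(c)] If $\omega$ visits height $c$ after $v$, then $\omega'=R_qR_p\omega$ is a walk, and $\omega$ is recoverable from $\omega'$. Given $z\in\{u-1,v\}$ and times $t\le z<t'$, one can also arrange that the heights of $\omega'$ satisfy
\begin{equation}\label{sep}
\max h'[0,t]<\min h'[t',n],
\end{equation}
with $\omega$ then recoverable from $\omega'$, $t$ and $t'$.
\end{itemize}
In (b), with $q=n$, and in (c), every descent of $\omega'$ which is contained neither in $[0,p]$ nor in $[q,n]$ has size at most $\sigma+s/5$.
\end{lemma}

\begin{proof}
Write $[r]$ for the largest of $1,2,4,\ldots$ not exceeding $r/100$, and $[r]=0$ if $r<100$. Let
\[
m=\max_{i\le j\le u}\big(2h(i)-h(j)\big),\qquad e=c+\sigma-m\le\sigma,
\]
and let $\ell=h(i)$ for the first maximizing pair $(i,j)$. Any maximizing pair is a descent. Its shadow cannot reach above that of the tooth, since it would then contain it. Thus $5h(i)-4h(j)\le5c-4\beta$. Substituting $h(j)=2h(i)-m$ gives
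\begin{equation}\label{ell}
0\le c-\ell\le 4e/3 .
\end{equation}
Every maximizing pair also satisfies $h(j)\le\beta+e$. Finally, if $t^-$ is the last visit to height $\beta$ before $u$, the definition of $m$ gives $h\le c-e/2$ on $[0,t^-]$.

Put $w=[\min(e,s)]$. By the last observation, $\omega[0,v]$ is a $w$-fold of kind (I), and in case (b) $\omega$ is a $w$-fold of kind (II). Take $p$ from Theorem \ref{refl}. To recover $\omega$ we need $w$, and $c$ to within $O(w+1)$, up to boundedly many choices. If $e>s/10$, the given approximation of $c$ suffices.

Suppose that $e\le s/10$. With boundedly many guesses we find a level in $[\beta+s/3,\beta+2s/3]$. Up to its last time at or below this level, the unfolded path agrees with $\omega$. This time is before $u$ and not before any maximizing pair. Hence $m$ and $\ell$ can be read from the output. The maximal height of the unfolded path is $m+e-2(c-h(p))$, which determines $e$ to within $e/25$. Now (\ref{ell}) locates $c$ to within $O(e)$. This proves (a) and (b).

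For (c), we may assume by reversal that $e\le e^\dagger$. First choose $p$ as in (a), and put $w^\dagger=[\min(e^\dagger,s)]$. Traversed backwards, $R_p\omega$ is a $w^\dagger$-fold of kind (I), with its tip at the original time $v$, at height $c^\dagger$ above its starting point. For its times $t^-$ and $t^+$ we take the first visit of $\omega$ to height $c$ after $v$, and the time $u$. Both arms are self-avoiding by (a), and $R_p\omega[0,u]$ lies at least $\sigma-6w$ below the tip. Theorem \ref{refl} gives $q$.

We undo the second reflection first. If $e^\dagger>s/10$, there is nothing to read. Otherwise $e\le e^\dagger\le s/10$, and we read $m,\ell$ from the start of $\omega'$ and $m^\dagger,\ell^\dagger$ from its end, as above. Since $h(n)=c^\dagger+\beta$,
\[
h'(n)-m^\dagger-\ell=e^\dagger+(c-\ell)-\theta,\qquad 0\le\theta\le4w+4w^\dagger .
\]
By (\ref{ell}) this lies between $e^\dagger/2$ and $3e^\dagger$. So we know $e^\dagger$ up to a bounded factor, and $\ell^\dagger$ locates $c^\dagger$ to within $O(e^\dagger)$. We thus recover $R_p\omega$ and $v$, and then apply (a).

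Let $\bar h$ be the height function of $R_vR_u\omega$. The difference $h'-\bar h$ vanishes on $[0,p]$, is at most $4w$ in absolute value on $[p,u]$, is constant on $[u,v]$, and changes by at most $4w^\dagger$ after $v$. To obtain (\ref{sep}), let $\kappa=\min\bar h[t',n]-\max\bar h[0,t]$, which is at least $1$ by (\ref{tooth}). Replace $w$ by $[\min(e,s,\kappa)]$ if $z=u-1$, and $w^\dagger$ by $[\min(e^\dagger,s,\kappa)]$ if $z=v$. Then for $i\le t$ and $j\ge t'$,
\[
\tfrac34\big(\bar h(j)-\bar h(i)\big)\le h'(j)-h'(i)\le\tfrac54\big(\bar h(j)-\bar h(i)\big),
\]
because the other reflection contributes an error only if $\bar h(j)-\bar h(i)\ge\sigma$. This gives (\ref{sep}), and shows that $\omega',t,t'$ determine $\kappa$ up to a factor $2$. If $z=u-1$, then $c$ is within $2\kappa$ of $\max h'[0,t]$. If $z=v$, then $c^\dagger$ is within $2\kappa$ of $h'(n)-\min h'[t',n]$. So recovery is also possible when the new minimum is $\kappa$.

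For the last assertion, note that $h'\ge c-s/10$ after time $p$ and $h'\le c+\sigma+s/10$ before time $q$.
\end{proof}

\section{Proof of Theorem \ref{bend}}

The main step is to bend a straight walk in one of two ways, without being able to choose which.

\begin{lemma}\label{flip}
Suppose that both coordinates of the unit vector $a$ in some frame are non-zero. Let $r_1,r_2$ be the reflections which change the sign of one of these coordinates. For every $\eta>0$ there are $\delta,C$ such that, for $L\ge1/\delta$, the walks with $\D(\omega/L,V(a,a))\le\delta$ split into two classes, and on class $k$ there is a random map as in the definition of availability with $g=r_k$. The class depends only on the part of $\omega$ before it first comes within distance $L/2$ of $2La$.
\end{lemma}

\begin{proof}
We may assume that both coordinates of $a$ are positive. Constants may depend on $a$. Let $\xi=\lceil3\delta L\rceil$, so that all descents of $y$ and of $h$ have size at most $\xi$. Everything below is determined by, and takes place in, the part of the walk within distance $O(\xi)$ of $La$. For small $\delta$ this gives the required locality.

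Let $S(x)$ be the largest size of a descent of $h$ whose shadow contains $x$. Fix a set $J$ of $\xi$ consecutive integers next to the height of $La$, and put
\[
W=\sum_{x\in J}(1+S(x))^{-1/2}\ge\xi(1+\xi)^{-1/2}.
\]
Pick $x\in J$ with probability $(1+S(x))^{-1/2}/W$. If $S(x)=0$, put $s=0$. Otherwise take a tooth $(u,v)$ of size $\sigma=S(x)$ whose shadow contains $x$, and let $s$ be the power of $2$ with $s\le\sigma<2s$. Note that $x$ and $s$ give $c$ and $\sigma$ to within $O(s)$. We construct an output such that
\begin{equation}\label{decode}
\text{the output, $x$ and $s$ leave $O(1)$ possibilities for $\omega$.}
\end{equation}

\emph{Case 0: $S(x)=0$.} The walk is below height $x$ until it first reaches it, and is never below it afterwards. At that time we reflect the future in the vertical line. The result is a walk, and (\ref{decode}) is clear.

\medskip
\emph{Case 1: $\max y[0,u]<\min\{y(i):i\ge v,\ h(i)\ge c-\sigma/3\}$.} The output is $R_p\omega$, with $p$ from Lemma \ref{unfold}(a). A self-intersection would involve times $i<p$ and $j>v$. Equality of heights would force $h(j)\ge2h(p)-c\ge c-\sigma/3$, but then $y(j)>y(i)$. So the output is a walk. Its last time of maximal height is $v$, which gives (\ref{decode}).

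If the condition holds for $\omega^\dagger$ instead, we work with $\omega^\dagger$. We then reverse the result and reflect it so that its initial part agrees with $\omega$. The same convention applies in the next case.

\medskip
\emph{Case 2: the condition of Case 1 fails for both $\omega$ and $\omega^\dagger$.} We unfold the tooth, and then reflect in a vertical line. For $z\in\{u-1,v\}$, consider the past depth $\max y[0,z]-y(z)$ and the future depth $y(z+1)-\min y[z+1,n]$. Let $d$ be the largest of these four numbers. By reversal we may assume that it is the past depth at $z$. Let $Y=\max y[0,z]$, first attained at time $\tau$, and let $t'>z$ be the first time with $y>Y$. Put
\[
Y_0=\max\{y(i):i\le u,\ h(i)\le\beta+\sigma/3\},\qquad Y_1=\min y[\tau,n],
\]
and $d'=Y-\min y[\tau,z]\ge d$. Failure of Case 1 for $\omega^\dagger$ says that $Y_0\ge\min y[v,n]$. With the definition of $d$, this yields
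\begin{gather*}
Y\le y(v)+d\le Y_0+2d+1,\\
\min y[u,n]\ge y(u-1)-d-1\ge Y_0-2d-1 .
\end{gather*}
Consequently,
\begin{equation}\label{depth}
0\le Y-Y_0\le2d'+1,\qquad d'\le Y-Y_1\le4d'+2 .
\end{equation}

Let $x_0$ be a multiple of $s/4$ in $[\beta+\sigma/3,\beta+2\sigma/3]$, and let $t_0$ be the last time before $u$ with $h\le x_0$. We choose a time $t\in[\tau,z]$ and an integer $w$ as follows.
\begin{itemize}
\item If $\tau\le t_0$, put $t=t_0$ and $w=\xi$.
\item If $\tau>t_0$, put $w=[d']$, in the notation of the previous proof. Choose a multiple $\rho$ of $\max(w,1)$ with $Y-d'\le Y_1+\rho\le Y-d'/2$. Let $t$ be the first time from $\tau$ on with $y\le Y_1+\rho$.
\end{itemize}
Apply Lemma \ref{unfold}(c) with $z,t,t'$ to obtain $\omega'$, which has the same $y$-coordinates as $\omega$. Let $t''$ be the last time with $h'\le\max h'[0,t]$. By (\ref{sep}), $t\le t''<t'$. With the roles of $y$ and $h$ exchanged, $\omega'[0,t'']$ is therefore a $w$-fold of kind (III) with tip $\tau$. Theorem \ref{refl} gives a time $p'\le\tau$. The output $\omega''$ is obtained by reflecting $\omega'$ after time $p'$ in the vertical line. It is self-avoiding on $[0,t'']$ and on $[p',n]$. Its parts before $p'$ and after $t''$ have no height in common, so it is a walk.

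We check (\ref{decode}). The heights of $\omega''$ are those of $\omega'$. There are $O(1)$ choices for $x_0$, and $t_0$ is the last time with $h'\le x_0$. If $\tau\le t_0$, we thus know $t$ and $w$, and we know $Y$ to within $O(\xi)$.

Suppose that $\tau>t_0$. The maximal $y$-coordinate of $\omega''$ is $Y'=2y(p')-Y_1$. We have $|y''-y|\le4w$ on $[0,\tau]$, and $Y_0\le\max y[0,t_0]\le Y$. So (\ref{depth}) gives
\[
d'/2\le Y'-\max y''[0,t_0]\le7d'+3 .
\]
This leaves $O(1)$ possibilities for $w$ and $\rho$, and $Y'$ locates $Y$ to within $O(w+1)$. Moreover, $t$ is the first time with $y''\ge Y'-\rho$. Indeed, from time $\tau$ on this inequality is equivalent to $y\le Y_1+\rho$. Before time $\tau$ it fails, since $y''\le Y+2w<Y'-\rho$ if $w\ge1$, and $y''<Y\le Y'-\rho$ if $w=0$.

In both situations we find $t$, and hence $t''$. Theorem \ref{refl} leaves $O(1)$ possibilities for $\omega'$. From $\omega'$ and $t$ we find $t'$, and Lemma \ref{unfold}(c) gives (\ref{decode}).

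\medskip
\emph{The load.} Fix an output. By (\ref{decode}), each pair $(x,s)$ accounts for $O(1)$ inputs, each of which chooses $x$ with probability at most $(1+s)^{-1/2}/W$. Call a family of pairs \emph{sparse} if it contains $O(s+1)$ values of $x$ for each $s$. A sparse family contributes $O(\sum_s(1+s)^{1/2}\xi^{-1/2})=O(1)$ to the load, since $s\le\xi$ is $0$ or a power of $2$. In Case 1, $x$ is within $O(s)$ of the maximal height of the output, so these pairs are sparse.

For Cases 0 and 2, define $S'$ and $W'$ from the heights of the output, with the same $J$. We claim that
\begin{equation}\label{weights}
S'(x)\le4s,\qquad W\ge W'-\sum_{x'\in J,\ |x'-x|\le22s}(1+S'(x'))^{-1/2}.
\end{equation}
In Case 0 the heights do not change. In Case 2 they are unchanged on $[0,p]$, and raised by some $\Delta\in[\sigma,2\sigma]$ on $[q,n]$.

A descent in $[0,p]$ whose shadow contains $x$ has size at most $\sigma$. A descent of $\omega$ in $[q,n]$ of size greater than $\sigma$ has a shadow which reaches above $x$ and does not contain $x$. It still misses $x$ after being raised. All other descents of the output have size at most $\sigma+s/5$. This proves the first inequality.

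Now let $x'$ lie below the shadow of the tooth. A descent of $\omega$ whose shadow contains $x'$ must end before time $p$. Otherwise it would end at height at least $\beta$, and its shadow would properly contain that of the tooth. Hence $S'(x')\ge S(x')$. In the same way, $S'(x'+\Delta)\ge S(x')$ for $x'$ above the shadow of the tooth. This proves the second inequality.

The pairs for which the sum in (\ref{weights}) exceeds $W'/2$ are sparse, because for fixed $s$ their ranges of summation overlap pairwise. For the other pairs $W\ge W'/2$, and they contribute at most a constant times
\[
\frac1{W'}\sum_{x\in J}\ \sum_{s\ge S'(x)/4}(1+s)^{-1/2}=O(1).
\]
So the load is bounded.

Case 1 changes the sign of $h$ in the later steps, while Cases 0 and 2 change that of $y$. Assign to $\omega$ whichever reflection is more likely, with a fixed rule for ties, and condition on obtaining it. This at most doubles the load.
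\end{proof}

\begin{lemma}\label{corner}
Suppose that $b\ne-a$, and that in some frame $a$ has positive height and $b$ has negative height. Then the reflection which changes the sign of the height is available at $V(a,b)$.
\end{lemma}

\begin{proof}
Let $w=\lceil\delta L\rceil$. For small $\delta$, a walk with $\D(\omega/L,V(a,b))\le\delta$ is a $w$-fold of kind (I). Its maximal height is known to within $O(w)$. Apply Theorem \ref{refl}.
\end{proof}

We next apply bends inside a longer walk.

\begin{lemma}\label{local}
Let $\Gamma$ be an arc from the origin, with interior points $P_1,\ldots,P_k$ in this order. Suppose that at $P_l$ it has a non-zero derivative with direction $a_l$, that $g_la_l\ne-a_l$, and that $g_l$ is available at $V(a_l,a_l)$. For $l=k,\ldots,1$ in turn, apply $g_l$ about the centre $P_l$ to the part of the curve after $P_l$. Suppose that the result $\Gamma'$ is an arc. Then for every $\eta>0$ there are $\delta,C$ such that for $L\ge1/\delta$, a random map of load at most $C$ takes walks with $\D(\omega/L,\Gamma)\le\delta$ to walks with $\D(\omega'/L,\Gamma')\le\eta$. Away from the $\eta$-neighbourhoods of the $P_l$, it acts on the steps by the same symmetries as on $\Gamma$.
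\end{lemma}

\begin{proof}
Choose $\eta_0$ small, and let $\delta_0\le\eta_0$ be given by availability for this accuracy. Then choose $\lambda$ small, and finally $\delta$ small. For $l=k,\ldots,1$, consider balls of radius $\delta_0\lambda L/10$ around $L(P_l-\lambda a_l)$ and $L(P_l+\lambda a_l)$. Round their centres to a grid of mesh $\delta_0\lambda L/100$, anchored at the start of the current path for the first ball, and at its end for the second.

Take the stretch from the first entrance into the first ball to the last visit to the second. The earlier part of the path follows $\Gamma$, and the later part follows a congruent copy of a final part of $\Gamma'$. Both are arcs, so the stretch is $\delta_0\lambda L$-close to a translate of $\lambda LV(a_l,a_l)$. Apply the bend to it, and move the rest of the path rigidly with $g_l$.

The first cutting time is determined by the part of the path before it, and the second by the part after it. Both can therefore be found from the output, given the two rounded centres, for which there are boundedly many choices. So the load is bounded.

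The intermediate paths need not be self-avoiding, but the final one is. It is $C_1\eta_0\lambda L$-close to $L\Gamma'$, where $C_1$ depends only on $k$. Two times in the same stretch, or in the same rigid part between modified zones, give distinct points. For any other two times, the corresponding subarc of $\Gamma'$ has diameter at least $\lambda/2$ and passes within $O(\eta_0\lambda)$ of a bend. Since $\Gamma'$ is an arc and $g_la_l\ne-a_l$, the endpoints of this subarc are at least $c_1\lambda$ apart, with $c_1>0$ depending only on $\Gamma'$. It suffices to take $\eta_0$ small compared with $c_1/C_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bend}]
Bends at the same point can be composed, by choosing the accuracy of the first small enough for the second. Suppose first that $a$ is parallel neither to an axis nor to a diagonal. By symmetry it makes an angle $\theta\in(0,\pi/4)$ with the $x_1$-axis. A symmetry $g$ is then determined by the angle of $ga$.

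In the frame $(x_1,x_2)$, Lemma \ref{flip} produces the outgoing angle $-\theta$ or $\pi-\theta$. In the second case we use Lemma \ref{corner} with the heights $x_1+x_2$ and then $x_1-x_2$, which gives
\[
\pi-\theta\ \to\ \pi/2+\theta\ \to\ -\theta .
\]
In the diagonal frame, Lemma \ref{flip} produces $\pi/2-\theta$ or $-\pi/2-\theta$. In the second case we use the heights $x_2$ and then $x_1$, which gives
\[
-\pi/2-\theta\ \to\ \pi/2+\theta\ \to\ \pi/2-\theta .
\]
So the reflections in both walls of the sector containing $a$ are available.

If $ga\ne-a$, pass from $a$ to $ga$ through adjacent sectors, the shorter way round. This writes $g=g_1\cdots g_k$ as a product of the two wall reflections, with all the directions $a,g_1a,\ldots,g_1\cdots g_ka$ in one open half-plane. A polygonal curve with these successive directions is an arc. Lemma \ref{local}, applied at $k$ points close to the middle of $V(a,a)$, shows that $g$ is available.

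Now let $a$ be parallel to an axis or a diagonal. There is a frame in which Lemma \ref{flip} applies, and both of its reflections turn $a$ through a right angle. Fix a large $k$. By van der Waerden's theorem \cite{vdW}, there is $N$ such that every $2$-colouring of $\{1,\ldots,N\}$ contains a monochromatic arithmetic progression of length $3k$. Take $N$ equally spaced points very close to the middle of $V(a,a)$, with short stretches around them as in Lemma \ref{local}. Colour each point by the class of its stretch. By the last assertion of Lemma \ref{flip}, this colour is not affected by bends at later points.

Split the walks into finitely many sets according to a monochromatic progression and its reflection $r$. Bend at the first two of every three consecutive points of the progression, as in Lemma \ref{local}. The result follows an arc which consists of a segment in direction $a$, a staircase with $k$ stairs, and another segment in direction $a$. The steps in the last segment are unchanged. At its own scale, the staircase is $O(1/k)$-close to a segment in the direction $a'$ of $2a+ra$.

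By the first part of the proof, $g$ is available at $V(a',a')$. If $k$ is large, we can apply it to the middle third of the staircase, as in the proof of Lemma \ref{local}. The directions $a,a',ga',ga$ lie within an angle of $\pi/2+2\arctan(1/2)<\pi$. Hence the constant $c_1$ of that proof does not depend on $k$, and the result is a walk. All modifications take place near the middle of $V(a,a)$, and the later steps are transformed by $g$.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

Let $\mathcal M$ be the set of curves from the origin, of $\ell^1$-length $1$, along which $x_1$ and $x_2$ are both non-decreasing. Parametrized by length they are Lipschitz arcs, so $\mathcal M$ is compact. We first stretch an arbitrary walk until it resembles such a curve.

\begin{lemma}\label{stretch}
For every $\delta>0$ there are $C<\infty$ and a map, at most $C$-to-one, which sends each walk $\omega$ of diameter at least $C$ to a walk $\omega'$ of the same length with $\D(\omega'/L,\Gamma_0)\le\delta$, for some $\Gamma_0\in\mathcal M$ and some $L$ within a factor $C$ of $\diam\omega$.
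\end{lemma}

\begin{proof}
Fix a large $K$ and repeat the following. Reflect the whole walk so that each of $x_1,x_2$ attains its minimum before it first attains its maximum. Let $\Lambda$ be the sum of the two side lengths of the bounding box, and $\sigma$ the largest size of a descent of $x_1$ or $x_2$. If $\sigma\le\Lambda/K$, stop.

Otherwise take the corresponding coordinate as height. A largest descent gives a tooth $(u,v)$. The walk visits $\beta$ before $u$ or visits $c$ after $v$, since otherwise the maximum would be attained before the minimum. Hence Lemma \ref{unfold}(b) or (c) applies to the walk or to its reversal. Use it with $s$ the largest power of $2$ not exceeding $\Lambda/K^3$.

This leaves the other coordinate unchanged. It increases $\Lambda$ by an amount between $\sigma/2$ and $2\sigma$, and increases $\sigma$ by at most $s\le\sigma/K^2$. So $\sigma/\Lambda$ is multiplied by at most $(1+K^{-2})/(1+(2K)^{-1})<1$, and we stop after a number of steps bounded in terms of $K$. The output of a step determines the previous $\Lambda$ up to a factor $3$. Thus there are boundedly many choices for $s$, and for $c$ and $\sigma$ to within $s$, and each step has bounded multiplicity.

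The final walk stays within distance $2\Lambda/K$ of the curve formed by the running maxima of its two coordinates. The $\ell^1$-length $L$ of this curve is at least $(1-2/K)\Lambda$. Take $K$ large in terms of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For arcs $\Gamma_1,\Gamma_2$ from the origin, write $\Gamma_1\Rightarrow\Gamma_2$ if for every $\eta>0$ there are $\delta,C$ such that, for all $L\ge1/\delta$, a random map of load at most $C$ takes walks $\delta L$-close to $L\Gamma_1$ to walks $\eta L$-close to $L\Gamma_2$. This relation is transitive, and is preserved under limits in $\Gamma_2$.

Let $\Gamma_0\in\mathcal M$. Cut it at points of differentiability into pieces of length less than $\eta$. Exchanging $x_1$ and $x_2$ on a piece changes the sign of its increment of $x_1-x_2$. Choosing these signs one after another, we obtain an arc $\Gamma_0'\in\mathcal M$ on which $|x_1-x_2|\le2\eta$. By Theorem \ref{bend} and Lemma \ref{local}, $\Gamma_0\Rightarrow\Gamma_0'$. Letting $\eta\to0$ gives $\Gamma_0\Rightarrow\Sigma$, where $\Sigma$ is the segment from $0$ to $(1/2,1/2)$.

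Approximate the target $\Gamma$ by a polygonal arc $\Pi$ from the origin whose edges are parallel to the diagonals. After rescaling and a lattice symmetry, $\Pi$ is obtained from $\Sigma$ by rotations through $\pm\pi/2$ at finitely many points. The same two results give $\Sigma\Rightarrow\lambda\Pi$ for some $\lambda>0$. Hence $\Gamma_0\Rightarrow\lambda\Pi$ for every $\Gamma_0\in\mathcal M$.

Fix the required accuracy, and let $\delta(\Gamma_0)$ be given by this last relation. By compactness, finitely many balls of radius $\delta(\Gamma_0)/2$ cover $\mathcal M$. Apply Lemma \ref{stretch} with $\delta$ much smaller than all their radii, round $L$ to a power of $1+\delta$, and then apply the random map belonging to a suitable ball. The diameter of the output is comparable to $L$, so each output arises from boundedly many values of $L$. The composition therefore has bounded load, and it is the map claimed in the theorem.

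A walk of length $n$ has diameter at least $\sqrt n-1$. For large $n$ the map is thus defined on all walks of length $n$, and the bound on the probability follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Every $F\in\mathcal K$ is a Hausdorff limit of arcs of diameter $1$ starting at the origin. To see this, take a spanning tree of the squares of a fine grid which meet $F$, go once around the tree, stopping just before the loop closes, and then translate and rescale slightly. The Hausdorff distance between the images of two curves is at most their distance in $\D$. By Theorem \ref{main}, every closed ball of positive radius around $F$ has probability bounded away from zero for large $n$. By the portmanteau theorem, it has positive mass under every subsequential limit.
\end{proof}

\end{document}
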